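\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\FP}{\operatorname{FP}}
\newcommand{\UFP}{\underline{\operatorname{FP}}}
\newcommand{\US}{\underline{\Sigma}}
\newcommand{\tZ}{\widetilde{\Z}}
\newcommand{\uu}{\mathfrak u}
\newcommand{\nn}{\mathfrak n}
\newcommand{\kk}{\mathfrak k}
\newcommand{\cc}{\mathfrak c}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ann}{\operatorname{Ann}}

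\title{Ordinary and Bredon Sigma invariants of soluble groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20J05, 20F16}

\begin{document}

\begin{abstract}
We compute $\Sigma^m(\Gamma,\Z)$ and the Bredon invariant $\US^m(\Gamma,\underline\Z)$, for every $m$, when the finitely generated group $\Gamma$ is virtually torsion-free soluble of finite Pr\"ufer rank or is virtually metabelian. For virtually soluble groups of type $\FP_\infty$ we obtain a sharp bound for the degree from which the two invariants agree. The metabelian case proves the $\FP_m$-Conjecture of Bieri and Groves and the homological $\Sigma^m$-Conjecture.
\end{abstract}

\maketitle

\section{Introduction}

A character of a group $G$ is a homomorphism $\chi:G\to\R$, possibly zero. We say that the monoid $G_\chi=\{g\mid\chi(g)\geq0\}$ is of type $\FP_m$ if the trivial left $\Z G_\chi$-module $\Z$ is. The rays $[\chi]$, $\chi\neq0$, with this property form the invariant $\Sigma^m(G,\Z)$ of Bieri and Renz \cite{BR}. Kochloukova and Mart\'inez-P\'erez \cite{KM} introduced a counterpart $\US^m(G,\underline\Z)\subseteq\Sigma^m(G,\Z)$ for proper actions, and proved in \cite[Thm.~E]{KM} that $\US^\infty=\Sigma^\infty$ for virtually soluble groups of type $\FP_\infty$. They proved the same for finite extensions of Thompson's group $F$, where $\Sigma^2=\Sigma^\infty$ and so equality follows for all $m\geq2$.

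Their soluble case rests on Meinert's formula for $\Sigma^\infty$ \cite{Me}. In finite degrees the equality can fail, and to our knowledge even the ordinary invariants of these groups were not known. Here we determine both invariants in every degree, without assuming type $\FP_\infty$. Throughout, $m\geq1$.

Let $N$ be a torsion-free nilpotent minimax normal subgroup of $G$ with $G/N$ finitely generated abelian. Let $\nn$ be the rational Lie algebra of $N$ and $M\subseteq\nn$ the additive span of $\log N$. For a prime $p$ let $\uu_p$ be the largest $\Q_p$-subspace of $M\otimes\Z_p$. It is $G$-invariant, hence an ideal of $\nn\otimes\Q_p$, and it is zero for almost all $p$. Over $\overline\Q_p$ the composition factors of the Lie algebra homology $H_i(\uu_p)$ are homomorphisms $\theta:G\to\overline\Q_p^\times$. Composing them with the $p$-adic valuation gives characters of $G$, the \emph{weights} of $H_i(\uu_p)$. Let $\cW_i$ be the set of these weights, for all $p$, and put
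$$\Delta_m(G)=\Big\{c_0\lambda+\sum_{j=1}^kc_j\alpha_j\ \Big|\ \lambda\in\cW_i,\ \alpha_j\in\cW_1,\ c_0,\dots,c_k>0,\ i\geq1,\ 0\leq k\leq m-i\Big\}.$$
The following is proved in Section \ref{secrank}.

\medskip
{\bf Theorem A.} {\it For $G$ as above and any character $\chi$, the monoid $G_\chi$ is of type $\FP_m$ if and only if $\Delta_m(G)\cap\R_{\geq0}\chi=\varnothing$. Thus $G$ is of type $\FP_m$ if and only if $0\notin\Delta_m(G)$, and then $\Sigma^m(G,\Z)^c=\{[\chi]\mid\chi\in\Delta_m(G)\}$.}

\medskip
The condition $0\notin\Delta_2(G)$ is the one in Abels' finite presentability theorem for soluble $S$-arithmetic groups \cite{Ab}. In higher degrees, answers were known for metabelian groups of finite rank \cite{Aa,Me} and for special families, such as Abels' groups \cite{AB,Wi} and $S$-arithmetic subgroups of Borel groups \cite{Sch}.

For metabelian groups we need no assumption on the rank. Let $A$ be a finitely generated module over a finitely generated abelian group $Q$. Write $\Delta(A)$ for the set of characters $v\neq0$ of $Q$ such that $A$ is not finitely generated over $\Z Q_v$; this is the cone over the set $\Sigma_A^c(Q)$ of \cite{BS}. Let $\Delta_m(A)$ be the set of sums of $k$ elements of $\Delta(A)$, $1\leq k\leq m$. The module $A$ is called $m$-tame if $0\notin\Delta_m(A)$. In Section \ref{secmeta} we prove the next result.

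\medskip
{\bf Theorem B.} {\it Let $1\to A\to G\to Q\to1$ be exact, with $G$ finitely generated and $A$, $Q$ abelian, and let $\chi$ be a character of $Q$. Then $G_\chi$ is of type $\FP_m$ if and only if $\Delta_m(A)\cap\R_{\geq0}\chi=\varnothing$. In particular, $G$ is of type $\FP_m$ if and only if $A$ is $m$-tame, and then $\Sigma^m(G,\Z)^c=\operatorname{conv}_{\leq m}\Sigma^1(G,\Z)^c$.}

\medskip
The last two assertions are the $\FP_m$-Conjecture \cite{BG1} and the homological $\Sigma^m$-Conjecture; for the latter take $A=G'$. Both were known for $m=2$ \cite{BS,HK} and for groups of finite Pr\"ufer rank \cite{Aa,Me}. The first was also known for split extensions when $m=3$ \cite{BH} and for modules of finite exponent and Krull dimension one \cite{Ko}, see also \cite{Bux}. Tameness was known to be necessary for split extensions \cite{Ko,No}.

In Section \ref{secbredon} we deduce the Bredon invariants. Recall that a finitely generated soluble group of finite Pr\"ufer rank is minimax and nilpotent-by-abelian-by-finite, and is virtually torsion-free unless it contains a quasicyclic group \cite{LR}. Soluble groups of type $\FP_\infty$ are virtually torsion-free of finite Pr\"ufer rank \cite{Kr}.

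\medskip
{\bf Theorem C.} {\it Let $\chi\neq0$ be a character of a finitely generated group $\Gamma$.

1. Let $\Gamma$ be virtually soluble of finite Pr\"ufer rank. If it is not virtually torsion-free, then $\US^m(\Gamma,\underline\Z)=\varnothing$. Otherwise choose a torsion-free normal subgroup $G$ of finite index with $N=G'$ nilpotent. Then $[\chi]\in\US^m(\Gamma,\underline\Z)$ if and only if
$$\Delta_m(C_G(K))\cap\R_{\geq0}\,\chi|_{C_G(K)}=\varnothing\quad\text{for every finite }K\leq\Gamma,$$
and $\Gamma$ is of Bredon type $\UFP_m$ if and only if no $\Delta_m(C_G(K))$ contains $0$. The Lie algebras that define $\Delta_m(C_G(K))$ are the fixed subalgebras $\uu_p^K$.

2. Let $\Gamma$ have a metabelian subgroup $G$ of finite index. Then $[\chi]\in\US^m(\Gamma,\underline\Z)$ if and only if $\ker\chi$ has finitely many conjugacy classes of finite subgroups and, for every finite $K\leq\Gamma$, the group $C=C_G(K)$ is finitely generated and $\Delta_m(C')\cap\R_{\geq0}\,\chi|_C=\varnothing$, where $C'$ is viewed as a $C/C'$-module.}

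\medskip
{\bf Theorem D.} {\it Let $\Gamma$, $G$, $N$ be as in the virtually torsion-free case of Theorem C.1. Let $s$ be the largest order of a finite subgroup of $\Gamma$, let $c\geq1$ bound the nilpotency class of $N$, and let $d$ be the dimension of the span of $\cW_1$.

1. We have $\Sigma^{scm}(\Gamma,\Z)\subseteq\US^m(\Gamma,\underline\Z)\subseteq\Sigma^m(\Gamma,\Z)$. If $\Gamma$ is of type $\FP_{scm}$, then it is of type $\UFP_m$.

2. We have $\US^m(\Gamma,\underline\Z)=\Sigma^m(\Gamma,\Z)$ for all $m>d$, and for all $m\geq d$ if $\Gamma$ is of type $\FP_\infty$. For each $d\geq2$ there is such a group of type $\FP_\infty$ for which equality fails for all $m<d$.}

\medskip
Part 2 contains the soluble case of \cite[Thm.~E]{KM}. Part 1 proves \cite[Conj.~5.1]{KMN}, which was established there for $m\leq2$. We do not treat soluble groups of infinite rank other than the virtually metabelian ones.

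As in \AA berg's work \cite{Aa}, we apply Brown's criterion \cite{Br} to complexes lying over a Euclidean space. For Theorem A the main step is Proposition \ref{annihilator}, whose proof adapts the passage to centralisers in Kirillov's orbit method. For Theorem B we let a region grow, as Bieri and Strebel do for $m=2$, and use Morse theory \cite{BB}. The local information comes from a toric compactification of the support of $A$, as in tropical geometry \cite{Te}.

\section{Some general facts about coefficient systems}

We use the following facts freely. If $G_\chi$ is of type $\FP_m$ then so is $G$, and $\Sigma^m(G,\Z)$ is open \cite{BR}. If $\chi=0$ or $G$ is finitely generated, type $\FP_m$ for $G_\chi$ is unaffected by passing to a subgroup of finite index in $G$ \cite[Thm.~9.3]{MMV}. By the separation theorem, if $\Psi$ and $\Theta$ are finite sets of linear forms on a real vector space, then
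\begin{equation}\label{separation}
\operatorname{conv}\Psi\cap\operatorname{cone}\Theta=\varnothing\ \Longrightarrow\ \text{some vector $v$ has }\Psi(v)>0\text{ and }\Theta(v)\leq0.
\end{equation}
Here $\operatorname{cone}\Theta$ is the set of non-negative combinations, including $0$.

Let $Z$ be a locally finite complex of convex polytopes. A \emph{coefficient system} $\cF$ on $Z$ consists of abelian groups $\cF(\sigma)$, one for each cell, and compatible maps $\cF(\sigma)\to\cF(\tau)$ for $\tau$ a face of $\sigma$. We write $\cF(x)$ for the value on the open cell containing $x$. The chain complex $C_*(Z;\cF)=\bigoplus_\sigma\cF(\sigma)$ is exact in $\cF$. Its homology is invariant under subdivision, so we subdivide whenever a given polyhedron has to be a union of cells. For an open union of cells $P$, let $\cF_P$ be the quotient of $\cF$ which equals $\cF$ on $P$ and is zero elsewhere. Thus $H_*(Z;\cF_P)=H_*(Z,Z\smallsetminus P;\cF)$. A system $X$ of non-empty sets gives a coefficient system $\Z X$, and $\tZ X$ denotes the kernel of its augmentation.

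A direct system $(M_R)$, indexed by large integers, is \emph{essentially zero} if each $M_R$ maps to zero in some $M_{R'}$. Two direct systems are \emph{interleaved} if there are maps $M_R\to M'_{R'}\to M_{R''}\to\cdots$ whose composites are the transition maps.

In Sections 2--5, $Q$ is free abelian of finite rank $r$ unless stated otherwise, and $E=Q\otimes\R$. Characters of $Q$ are linear forms on $E$. Given $\chi$ and $R>0$ we put
$$\Omega_R=\{q\in E\mid\chi(q)\geq-R\}.$$
We need the following form of Brown's criterion.

\begin{lemma}\label{brown}
Let $G/N=Q$ act on $E$ by translations, preserving a cell structure, and let $(X_R)$ be a direct system of $G$-equivariant systems of sets on $E$. Assume that $N$ acts transitively on each $X_R(q)$ with finitely generated nilpotent stabilisers, and that $\varinjlim X_R(q)$ is a point. For a character $\chi$ of $Q$, the monoid $G_\chi$ is of type $\FP_m$ if and only if $H_n(\Omega_R;\tZ X_R)$ is essentially zero for all $n<m$.
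\end{lemma}

\begin{proof}
Choose one cell in each $Q$-orbit, working down from the top dimension, so low with respect to $\chi$ that the $Q_\chi$-translates of the chosen cells form a subcomplex $\Omega'_R\supseteq\Omega_R$. We may take the $\Omega'_R$ increasing, and each lies in some $\Omega_{R'}$. The terms of $C_*(\Omega'_R;\Z X_R)$ are finite sums of modules $\Z G_\chi\otimes_{\Z H}\Z$ with $H\leq N$ finitely generated nilpotent, so they are of type $\FP_\infty$. The direct limit of these complexes is $C_*(E;\Z)$, a resolution of $\Z$. Hence for every direct product
$$\operatorname{Tor}_n^{\Z G_\chi}\Big(\prod\Z G_\chi,\Z\Big)=\varinjlim_R\prod H_n(\Omega'_R;\Z X_R)=\varinjlim_R\prod H_n(\Omega_R;\Z X_R).$$
A system $(M_R)$ is essentially zero if and only if $\varinjlim\prod M_R=0$ for all products. Now apply the Bieri--Eckmann criterion \cite[Thm.~1.3]{Bi}.
\end{proof}

An \emph{open polyhedron} is a subset $P\subseteq E$ given by finitely many linear inequalities $f_i>c_i$. If $P\neq\varnothing$, the span $W_P$ of the $f_i$ depends only on $P$. We call $P$ a \emph{prism} if it is non-empty and has bounded image in $E/W_P^\perp$. For $\lambda\in\Hom(Q,\Z)$ and a prime $p$, which we omit from the notation, define coefficient systems
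$$\cE^\lambda_R(q)=\Q_p/p^{\lceil\lambda(q)\rceil-R}\Z_p,\qquad\cE^\lambda=\cE^\lambda_0\cong\cE^\lambda_R.$$

\begin{lemma}\label{prism}
Let $P$ be a non-empty open polyhedron.
\begin{itemize}
\item[i)] For an abelian group $B$, the group $H_n(E;B_P)$ is $B$ if $P$ is a prism and $n=\dim W_P$, and is zero otherwise.
\item[ii)] $H_n(E;\cE^\lambda_P)=0$ unless $n=\dim W_P$ and $P_j=P\cap\{\lambda>j\}$ is a prism for some $j\in\Z$. In that case $\lambda\in W_P$ and the group is $\Q_p/p^a\Z_p$, where $a=\lceil\sup_P\lambda\rceil$. Passing to a smaller such $P$ with the same $W_P$ induces the natural projection.
\end{itemize}
\end{lemma}

\begin{proof}
The set $E\smallsetminus P$ is homotopy equivalent to a sphere of dimension $\dim W_P-1$ if $P$ is a prism, and is contractible otherwise. This gives i). For ii) use the exact sequence
$$0\to\bigoplus_{j\in\Z}(p^{j+1}\Z_p)_{P_j}\to\bigoplus_{j\in\Z}(p^j\Z_p)_{P_j}\to\cE^\lambda_P\to0,$$
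where the first map sends $x$ in the $j$th summand to the difference of its copies in the summands $j$ and $j+1$. If no $P_j$ is a prism, and in particular if $\lambda\notin W_P$, all homology vanishes by i). Otherwise $P_j$ is a prism with $W_{P_j}=W_P$ for $j<a$ and is empty for $j\geq a$. The first map then induces in degree $\dim W_P$ an injection with cokernel $\Q_p/p^a\Z_p$.
\end{proof}

Let $W$ be a space of linear forms. We say that a coefficient system $\cE$ has \emph{level} $W$ if $H_n(E;\cE_P)=0$ for every non-empty open polyhedron $P$ and all $n<\dim(W+W_P)$. By the lemma, constant systems have level $0$ and $\cE_R^\lambda$ has level $\R\lambda$. If $\cE$ has level $W$, then $\cE_{\{\chi<-R\}}$ has level $W+\R\chi$.

\section{The case of graded $p$-adic nilpotent groups}\label{secpadic}

Let $S$ be a finite set of primes, $\mathbf k=\prod_{p\in S}\Q_p$ and $\varpi=(p)_{p\in S}\in\mathbf k$. Let $\uu=\bigoplus\uu_\alpha$ be a nilpotent Lie algebra, finitely generated as a $\mathbf k$-module and graded by $\Hom(Q,\Z)$. The degrees that occur in a graded module are its weights. Let $U$ be the set $\uu$ with the Baker--Campbell--Hausdorff product. A \emph{graded subgroup} is a graded $\mathbf k$-subalgebra regarded as a group; we use capital letters for the groups and gothic letters for the algebras.

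A lattice, that is, a compact open additive subgroup, $\Lambda=\bigoplus\Lambda_\alpha$ of $\uu$ is \emph{admissible} if
$$U_q=\bigoplus_\alpha\varpi^{\lceil\alpha(q)\rceil}\Lambda_\alpha$$
is a subgroup of $U$ for every $q\in E$. Graded subgroups and quotients inherit admissible lattices. Fix such a lattice and put $X(q)=U/U_q$. This is a system of $U$-sets for any cell structure containing the hyperplanes $\alpha\in\Z$ for the non-zero weights $\alpha$.

\begin{lemma}\label{normalform}
Let $C_1,\dots,C_l$ be graded subgroups such that the sets $\Phi_j$ of weights of $\uu/\cc_j$ are pairwise disjoint, and put $X_j(q)=C_jU_q/U_q$. For $J\subseteq\{1,\dots,l\}$ let $\cF^l_J$ be the quotient of $\Z[\bigcap_{j\notin J}X_j]$ by the span of the elements lying in some $X_j$ with $j\in J$. Then $\cF^l_J$ has a well-ordered ascending filtration with factors $\Z_P$, where each $P$ is defined by inequalities $\alpha>c$ with $\alpha$ a weight of $\uu$, and some $\alpha\in\Phi_j$ occurs for each $j\in J$. The system $\tZ X$ has a filtration of the same kind in which each $P$ involves at least one inequality.
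\end{lemma}

Here an empty intersection is $X$, so $\cF^0_\varnothing=\Z X$.

\begin{proof}
The normaliser of a proper graded subalgebra is graded and strictly larger. So the chain $U\geq C_1\geq C_1\cap C_2\geq\cdots$ can be refined to a graded subnormal series $U=U^1\rhd\dots\rhd U^{n+1}=1$ with $U^i/U^{i+1}\cong\Q_{p_i}$, of weight $\alpha_i$ say. Choose $e_i$ in the $p_i$-component of $\Lambda_{\alpha_i}\cap\uu^i$ whose image generates the image of $\Lambda\cap\uu^i$ over $\Z_{p_i}$.

For $t\in T=\prod_i\Z[1/p_i]_{\geq0}$ let $u_t$ be the group product $(t_1e_1)\cdots(t_ne_n)$, and put
$$P_t=\{q\mid t_i<p_i^{\lceil\alpha_i(q)\rceil}\text{ for all }i\}.$$
This set is defined by one inequality $\alpha_i>c$ for each $t_i\neq0$. By adjusting the coordinates from left to right, we see that each coset $uU_q$ contains exactly one $u_t$ with $q\in P_t$. We call it the normal form of the coset.

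Well-order $\Z[1/p]_{\geq0}$ so that numbers with fewer non-zero digits in base $p$ come first, and order $T$ lexicographically. If $q\notin P_t$, passing to the normal form of $u_tU_q$ deletes some digits of the first offending coordinate and keeps the earlier coordinates. So the normal form precedes $t$. Hence the subsystem of $\Z X$ spanned by the $u_{t'}U_q$ with $t'\leq t$ has at $q$ the basis $\{t'\leq t\mid q\in P_{t'}\}$. These subsystems filter $\Z X$ with factors $\Z_{P_t}$. The first is a constant system that splits the augmentation, which gives the last assertion.

Let $I_j$ be the set of indices of the factors between $C_1\cap\dots\cap C_{j-1}$ and $C_1\cap\dots\cap C_j$. Then $\alpha_i\in\Phi_j$ for $i\in I_j$. If $i\notin I_j$ then $e_i\in\cc_j$: for later indices this holds by construction, and for earlier ones because $\alpha_i\notin\Phi_j$. Thus $\cc_j$ is spanned by the $e_i$ with $i\notin I_j$. Taking normal forms inside $C_j$ shows that $X_j(q)$ consists of the cosets whose normal form has $t_i=0$ for $i\in I_j$. So the induced filtration of $\cF^l_J$ has the factors $\Z_{P_t}$ for those $t$ which are non-zero on $I_j$ precisely when $j\in J$.
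\end{proof}

We write $I(A)$ for the augmentation ideal of $\Z A$.

\begin{proposition}\label{annihilator}
Let $W_U$ be the span of the weights of $\uu$, and let $W$ be a space of linear forms. There is a possibly empty product $\fa$ of ideals $I(A)$, with $A$ non-trivial graded normal subgroups of $U$, which depends only on $\uu$ and $W$ and satisfies
$$\fa\,H_n(E;\cE\otimes\Z X)=0$$
whenever $\cE$ has level $W$ and $n<\dim(W+W_U)$.
\end{proposition}

\begin{proof}
Put $W_0=W$. If $W_U\not\subseteq W_{j-1}$, take the last term of the lower central series of $\uu$ that has a weight $\beta_j\notin W_{j-1}$. Choose in it an element $y_j\neq0$ of that weight and put $W_j=W_{j-1}+\R\beta_j$. The process ends with $W_d=W+W_U$. Let $C_j$ be the centraliser of $y_j$. Let $\kk_j$ be the subalgebra generated by the $\uu_\alpha$ with $\alpha\notin W_j$. It is an ideal, since it is normalised by each $\uu_\alpha$ with $\alpha\in W_j$.

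The next term of the lower central series has all its weights in $W_{j-1}$. Therefore it is centralised by $\kk_{j-1}$, and
$$\Phi_j\subseteq-\beta_j+W_{j-1}\subseteq W_j\smallsetminus W_{j-1}.$$
So Lemma \ref{normalform} applies, $K_l\leq C_j$ for $j\leq l$, and $\uu=\kk_{j-1}+\cc_j$. It follows that $\mathbf ky_j+[\uu,y_j]$ is an abelian graded ideal contained in $\kk_{j-1}$. Call the corresponding group $A_j$. Conjugation by $x\in K_{j-1}$ sends $y_j$ to $y_j+[x,y_j]$, so $A_j$ is generated by the $K_{j-1}$-conjugates of $\mathbf ky_j$.

Put $\fa_d=\Z$ and $\fa_{l-1}=\fa_lI(A_l)\fa_l$. Then $\fa_l\subseteq\Z K_l$ is invariant under conjugation. Fix $n<\dim W_d$. We prove by descending induction on $l$ that $\fa_l$ annihilates $H_n(E;\cE_P\otimes\cF^l_J)$ for every $J\subseteq\{1,\dots,l\}$ and every $P$ of the form $\{\beta_j>c_j\text{ for }j\leq l,\ j\notin J\}$. The case $l=0$ is the proposition.

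If $l=d$, the system is filtered with factors $\cE_{P'}$, where $P'$ is empty or $W_{P'}$ meets every $W_j\smallsetminus W_{j-1}$. Then $W+W_{P'}\supseteq W_d$, so $H_n$ vanishes.

Assume the claim for $l$, and let $J$, $P$ be data for $l-1$. There is an exact sequence
$$H_n(E;\cE_P\otimes\cF^l_J)\to H_n(E;\cE_P\otimes\cF^{l-1}_J)\to H_n(E;\cE_P\otimes\cF^l_{J\cup\{l\}})$$
of $(K_{l-1}\cap C_l)$-modules. Write it as $M'\to M\to M''$. By induction $\fa_lM''=0$. Let $y\in\mathbf ky_l$. There is an integer $c_l$ such that $y\in U_q$ whenever $\beta_l(q)\leq c_l$, and for such $q$ the element $y$ fixes $X_l(q)$ pointwise. So the endomorphism $y-1$ of $\cF^l_J$ factors $K_l$-equivariantly through $(\cF^l_J)_{\{\beta_l>c_l\}}$. By induction $\fa_l(y-1)M'=0$, and hence $\fa_l(y-1)\fa_lM=0$. The elements $g\in K_{l-1}$ with $\fa_l(g-1)\fa_lM=0$ form a normal subgroup of $K_{l-1}$. This subgroup contains $A_l$, so $\fa_{l-1}M=0$.
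\end{proof}

Now let $(\Lambda_R)$ be an increasing sequence of admissible lattices with union $\uu$, giving groups $U_{q,R}$ and systems $X_R$. Let $K$ be a graded normal subgroup. Put $K_{q,R}=K\cap U_{q,R}$, and use bars for the objects attached to $\bar U=U/K$. Homology of groups is that of abstract groups, with integer coefficients by default. Homology of Lie algebras is taken over $\mathbf k$.

\begin{lemma}\label{lazard}
Let $b\geq1$.
\begin{itemize}
\item[i)] The direct system of coefficient systems $q\mapsto\Ind_{\bar U_{q,R}}^{\bar U}H_b(K,K_{q,R})$ has a finite $\bar U$-invariant filtration in which each factor is essentially zero or is interleaved with $\cE^\lambda_R\otimes\Z\bar X_R$ for a weight $\lambda$ of $H_b(\kk)$.
\item[ii)] Modulo coefficient systems of finite exponent, $q\mapsto H_b(K,K_{q,R})$ is isomorphic to $\bigoplus_\mu\cE^\mu$, compatibly with changing $R$. Here $\mu$ runs over the weights of the $H_b(\kk_p)$, $p\in S$, with multiplicity.
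\end{itemize}
\end{lemma}

\begin{proof}
The group $K$ is the rationalisation of $K_{q,R}$, so $\widetilde H_*(K)=\widetilde H_*(K_{q,R})\otimes\Q$ \cite{HMR}. Hence $H_b(K,K_{q,R})\cong H_b(K_{q,R};\Q/\Z)$. Now $K_{q,R}$ is a product of nilpotent poly-$\Z_p$ groups. For these, abstract and continuous homology with coefficients $\Z/n$ agree, by induction on a central series. Their continuous homology over $\Z_p$ is finitely generated, and after tensoring with $\Q_p$ it is naturally the homology of the Lie algebra \cite[V.2.4.10]{La}. So universal coefficients give a natural exact sequence
$$0\to H_b(\kk)/L_{q,R}\to H_b(K,K_{q,R})\to T_{q,R}\to0$$
with $L_{q,R}$ a lattice and $T_{q,R}$ finite. Its direct limit over $R$ is zero.

For $t\in Q$, the automorphism acting on $\uu_\alpha$ by $\varpi^{\alpha(t)}$ carries $K_{q,R}$ to $K_{q+t,R}$. As there are finitely many $Q$-orbits of cells, the $T_{q,R}$ have bounded order for fixed $R$, and form an essentially zero system of coefficient systems. For the same reason, if $L$ is a graded lattice of $H_b(\kk)$ and $L_q=\bigoplus\varpi^{\lceil\mu(q)\rceil}L_\mu$, then
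$$\varpi^{-a(R)}L_q\subseteq L_{q,R}\subseteq\varpi^{-a'(R)}L_q$$
for all $q$, with $a(R)\to\infty$. This proves ii). For i), intersect the $L_{q,R}$ with a maximal graded flag of $H_b(\kk)$ on whose factors $U$ acts trivially, and induce up to $\bar U$.
\end{proof}

Define $\Delta_m$ from the weights of the $H_i(\uu)$ as in the introduction.

\begin{lemma}\label{direction}
Assume $\Delta_m\cap\R_{\geq0}\chi=\varnothing$. Let $b\geq1$, and let $\Psi$ consist of the weights of $\bar\uu$ and at most one weight of $H_b(\kk)$. Put $e=\dim\langle\Psi\rangle$ if $\chi=0$ and $e=\dim\langle\Psi,\chi\rangle-1$ otherwise. If $e+b\leq m$, then some $v\in E$ has $\Psi(v)>0$ and $\chi(v)\leq0$.
\end{lemma}

\begin{proof}
Every weight of $\bar\uu$ is a non-empty sum of weights of $H_1(\bar\uu)$, and these are weights of $H_1(\uu)$. We claim that every weight of $H_b(\kk)$ is a weight $\lambda$ of some $H_i(\uu)$, $1\leq i\leq b$, plus a sum of weights of $H_1(\bar\uu)$. Since $\bar\uu$ acts nilpotently, it suffices to check this for $H_0(\bar\uu;H_b(\kk))$. By the Hochschild--Serre spectral sequence, a weight of this space is a weight of $H_b(\uu)$ or of $\bigwedge^a\bar\uu\otimes H_{b+1-a}(\kk)$ for some $a\geq2$. The claim follows by induction on $b$.

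So we may replace $\Psi$ by the set $\Psi'$ consisting of the weights of $H_1(\bar\uu)$ and at most one such $\lambda$. The span is unchanged. If there is no $v$, then $\operatorname{conv}\Psi'$ meets $\R_{\geq0}\chi$ by \eqref{separation}. Let $\delta$ be the point of the intersection farthest from $0$. If $\chi\neq0$, it lies on a supporting hyperplane of $\operatorname{conv}\Psi'$ in $\langle\Psi,\chi\rangle$. So in both cases Carath\'eodory's theorem writes $\delta$ as a convex combination of at most $e+1$ elements of $\Psi'$. Thus $\delta\in\Delta_{e+b}\subseteq\Delta_m$, a contradiction.
\end{proof}

\begin{proposition}\label{sufficient}
If $\Delta_m\cap\R_{\geq0}\chi=\varnothing$, then $H_n(\Omega_R;\tZ X_R)$ is essentially zero for $n<m$.
\end{proposition}

\begin{proof}
For each graded normal subgroup $K$ consider the hyperhomology
$$\cH^K_n(R)=H_n\big(K;C_*(\Omega_R;\tZ X_R)\big),$$
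a direct system of $\bar U$-modules. We show that it is essentially zero for $n<m$; the case $K=1$ is the proposition. Call a system $(M_R)$ of $\bar U$-modules \emph{small} if $(\fa M_R)$ is essentially zero for some possibly empty product $\fa$ of ideals $I(A)$, with $A\neq1$ graded and normal in $\bar U$. Smallness passes to subsystems, quotients, extensions and interleaved systems.

\smallskip
1. We first show that $\cH^K_n$ is small for $n<m$. Let $\cF$ be the kernel of $\tZ X_R\to\tZ\bar X_R$. Then
$$H_j(K;\tZ\bar X_R)=H_j(K)\otimes\tZ\bar X_R,\qquad H_{b-1}(K;\cF(q))=\Ind_{\bar U_{q,R}}^{\bar U}H_b(K,K_{q,R}).$$
The nilpotent group $U$ acts nilpotently on $H_j(K)$ \cite{HMR}. By the hyperhomology spectral sequence and Lemma \ref{lazard} i), it suffices to prove that the systems
$$H_a(\Omega_R;B\otimes\tZ\bar X_R)\quad(a+1\leq m),\qquad H_a(\Omega_R;\cE^\lambda_R\otimes\Z\bar X_R)\quad(a+b\leq m)$$
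are small, where $B$ is a trivial module and $\lambda$ is a weight of $H_b(\kk)$, $b\geq1$. In the first case put $b=1$ and let $\Psi$ be the set of weights of $\bar\uu$. In the second case add $\lambda$ to this set. Define $e$ as in Lemma \ref{direction}. If $\mathcal G$ is the coefficient system in question, we have an exact sequence
$$H_{a+1}(E;\mathcal G_{\{\chi<-R\}})\to H_a(\Omega_R;\mathcal G)\to H_a(E;\mathcal G),$$
whose first term is zero if $\chi=0$.

If $a<e$, the outer terms are small by Proposition \ref{annihilator} applied to $\bar U$. In the first case we use here that the inclusion $\tZ\bar X_R\to\Z\bar X_R$ splits as a map of coefficient systems. If $a\geq e$, Lemma \ref{direction} provides a vector $v$. A polyhedron defined by at least one inequality $\alpha>c$ with $\alpha\in\Psi$, and possibly by $\chi<-R$, is not a prism, because it is stable under adding $v$. So the outer terms vanish by Lemmas \ref{normalform} and \ref{prism}.

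\smallskip
2. We now use induction on the length of $\bar\uu$ as a $\mathbf k$-module, and for fixed $K$ on $n$. Let $A=K_1/K\neq1$ be graded and normal in $\bar U$. There is a spectral sequence $H_a(A;\cH^K_b)\Rightarrow\cH^{K_1}_{a+b}$. As $\cH^{K_1}_n$ and the $\cH^K_b$ with $b<n$ are essentially zero, so is $H_0(A;\cH^K_n)$. That is, each $\cH^K_n(R)$ maps into $I(A)\cH^K_n(R')$ for some $R'$. By iteration, for any product $\fa$ as above it maps into some $\fa\cH^K_n(R'')$. By step 1 the system is essentially zero.
\end{proof}

\begin{proposition}\label{necessary}
If $\chi\in\Delta_m$, then $H_n(\Omega_R;\tZ X_R)$ is not essentially zero for some $n<m$.
\end{proposition}

\begin{proof}
Write $\chi=c_0\lambda+\sum_{j=1}^kc_j\alpha_j$ as in the definition of $\Delta_m$, with $\lambda$ a weight of $H_i(\uu_p)$ and $i+k\leq m$. By Carath\'eodory's theorem for cones we may assume that $\alpha_1,\dots,\alpha_k$ are linearly independent, and that $\lambda,\alpha_1,\dots,\alpha_k$ are linearly independent if $\chi\neq0$. (If $\lambda$ is discarded in the process, one of the $\alpha_j$ takes its place, with $i=1$.)

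Choose non-zero linear maps $H_1(\uu)\to\Q_{p_j}$ supported in weight $\alpha_j$, and compose them with $\Q_{p_j}\to\Q_{p_j}/\Z_{p_j}\hookrightarrow\C^\times$. Let $\psi:U\to\C^\times$ be the product of the resulting homomorphisms. Let $V$ be the ring $\Z[\psi(U)]$, with $U$ acting through $\psi$. The set of $q$ with $\psi(U_{q,R})=1$ has the form $P_R=\{\alpha_j>a_j(R),\ 1\leq j\leq k\}$, and it decreases with $R$. If the proposition fails, then
$$\cH_n(R)=H_n\big(U;V\otimes C_*(\Omega_R;\tZ X_R)\big)=H_{n+1}\big(\Omega_R;C_*(U,U_{q,R};V)\big)$$
is essentially zero for $n<m$. The equality is Shapiro's lemma, and on the right the relative bar complexes form a complex of coefficient systems in the variable $q$.

If $H\leq U$ and $\psi(H)\neq1$, then $H_b(H;V)$ has exponent bounded in terms of $b$ and $U$. To see this put $H_0=H\cap\ker\psi$. Induction on a central series shows that $H$ acts nilpotently on $H_j(H_0)$, with length bounded in terms of $j$ and the class of $U$. Some $h\in H/H_0$ has prime order $\ell\in S$. For a trivial module $B$ the central element $h$ acts on $H_*(H/H_0;B\otimes V)$ both trivially and as $\psi(h)$. So these groups are killed by $\psi(h)-1$, which divides $\ell$. The bound follows from the Lyndon--Hochschild--Serre spectral sequence.

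Write $\approx$ for an isomorphism modulo groups of finite exponent that is compatible with changing $R$. We claim that
\begin{equation}\label{approx}
\cH_n(R)\approx V\otimes H_{n+1}\big(\Omega_R;C_*(U,U_{q,R})_{P_R}\big).
\end{equation}
For $k=0$ this is an equality. For $k\geq1$ the previous paragraph gives
$$\cH_n(R)\approx H_n\big(\Omega_R;C_*(U_{q,R};V)\big)\approx V\otimes H_n\big(\Omega_R;C_*(U_{q,R})_{P_R}\big).$$
Neither $P_R$ nor $P'_R=P_R\cap\{\chi<-R\}$ is a prism, so $H_*(\Omega_R;C_*(U)_{P_R})=0$. This proves \eqref{approx}.

We have $\dim W_{P_R}=k$, and $\dim W_{P'_R}=k+1$ if $\chi\neq0$. By Lemma \ref{prism} and the sequence of the pair $(E,\Omega_R)$, the homology $H_*(\Omega_R;\cE^\mu_{P_R})$ is concentrated in degree $k$ for every $\mu$. So Lemma \ref{lazard} ii) and \eqref{approx} give
$$\cH_{k+i-1}(R)\approx V\otimes\bigoplus_\mu H_k(\Omega_R;\cE^\mu_{P_R}),$$
where $\mu$ runs over the weights of $H_i(\uu)$. Consider $\mu=\lambda$. If $\chi=0$, then $P_R\cap\{\lambda>j\}$ is a prism for $j\ll0$. If $\chi\neq0$, then $\lambda\notin W_{P_R}$, so $H_k(\Omega_R;\cE^\lambda_{P_R})=H_{k+1}(E;\cE^\lambda_{P'_R})$, and $P'_R\cap\{\lambda>j\}$ is a prism for $j\ll0$. In both cases the summand is $V\otimes\Q_p/\Z_p$, with surjective transition maps. This group has infinite exponent, so $\cH_{k+i-1}$ is not essentially zero, a contradiction.
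\end{proof}

\section{Soluble groups of finite Pr\"ufer rank}\label{secrank}

Let $G$, $N$, $\nn$ and $M$ be as in Theorem A, and identify $N$ with $\log N$. There is an integer $n_0\geq1$ with
\begin{equation}\label{sandwich}
n_0M\subseteq N\subseteq M,
\end{equation}
see \cite[Ch.~6]{Se}. It follows that the $\uu_p$ are unchanged if we replace $N$ by a subgroup of finite index, or by a normal subgroup with finitely generated abelian quotient. The next lemma is a case of the theorem on nilpotent near-supplements \cite[Ch.~10]{LR}.

\begin{lemma}\label{supplement}
There is a finitely generated nilpotent subgroup $H\leq G$ with $|G:NH|<\infty$.
\end{lemma}

\begin{proof}
If $G$ acts unipotently on $N/N'\otimes\Q$, then $G$ is nilpotent and the claim is clear. Otherwise this module has a non-trivial simple quotient, since $G/N$ is abelian. Let $N/N_1$ be the image of $N$ in it, and let $g\in G$ act non-trivially. Then $g-1$ is injective on $N/N_1$, so it has finite cokernel. Hence the coset $gN/N_1$ is a union of finitely many $N$-conjugacy classes, which $G$ permutes. The preimage $G_1$ of the centraliser of $gN_1$ thus satisfies $|G:NG_1|<\infty$ and $G_1\cap N=N_1$. Apply induction on $\dim\nn$ to $G_1$.
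\end{proof}

\begin{proof}[Proof of Theorem A]
It suffices to treat the case $\chi=0$ and the case of finitely generated $G$. Indeed, if $G$ is not finitely generated, the first case gives $0\in\Delta_1(G)$, so both conditions fail for all $\chi$. Replacing $N$ by $N\cap\ker\chi$, we may assume $\chi(N)=0$. Passing to subgroups of finite index, we may also assume that $G=NH$ as in Lemma \ref{supplement}, that $Q=G/N$ is free abelian, and that the image of $H$ in $\mathrm{GL}(\nn)$ has connected Zariski closure.

As $N$ is minimax, there are a finitely generated subgroup $M_0\leq M$ and a finite set of primes $S$ such that $M/M_0$ is an $S$-torsion group. Put $\hat\nn=\nn\otimes\mathbf k$ and $\uu=\prod_{p\in S}\uu_p$. Since $H$ is nilpotent with connected closure, $\nn\otimes\overline\Q_p$ is the sum of its generalised eigenspaces. Collecting those whose eigenvalues have the same valuations gives an $H$-invariant Lie algebra grading of $\hat\nn$ by characters of $Q$. After passing to finite index again, these are integer valued. The ideal $\uu$ is graded, and its set $\Delta_m$ is $\Delta_m(G)$.

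The finitely generated group $H\cap N$ lies in weight $0$, because $H$ is nilpotent. The closure $\hat M$ of $M$ is $\prod_{p\in S}M\otimes\Z_p$, and $\hat M/\uu$ is an $H$-invariant lattice in $\hat\nn/\uu$. So this quotient has weight $0$ too. By \eqref{sandwich}, the closure of $N$ contains $U$.

The maps $\varpi^{-\alpha(h)}h$, $h\in H$, on $\hat\nn_\alpha$ form a finitely generated triangularisable group whose eigenvalues are units. Such a group is bounded. So there is a graded lattice $\Lambda\subseteq\hat\nn$ with $h\Lambda_\alpha=\varpi^{\alpha(h)}\Lambda_\alpha$ for all $h\in H$. Put
$$\Lambda_R=\sum_{j\geq1}\varpi^{-Rj^2}(\Lambda\cap\gamma_j\hat\nn).$$
Then $[\Lambda_R,\Lambda_R]\subseteq\varpi^{2R-c}\Lambda_R$ for a constant $c$. By the Baker--Campbell--Hausdorff formula, $\Lambda_R$ is admissible for large $R$. The corresponding compact open subgroups $\hat N_{q,R}$ satisfy $h\hat N_{q,R}h^{-1}=\hat N_{q+\bar h,R}$, where $\bar h$ is the image of $h$ in $Q$.

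For large $R$ and all $q$, the group $\hat N_{q,R}$ contains $H\cap N$, and its image in $\hat\nn/\uu$ contains that of $N$. Hence $N\hat N_{q,R}=U\hat N_{q,R}$. Writing $N_{q,R}$ and $U_{q,R}$ for the intersections of $\hat N_{q,R}$ with $N$ and $U$, we get
$$X_R(q)=U/U_{q,R}=N/N_{q,R}.$$
The group $N_{q,R}$ lies in a rational multiple of $M_0$, so it is finitely generated. The rule $nh\cdot xN_{q,R}=n\,hxh^{-1}N_{q+\bar h,R}$ defines an action of $G$ on $X_R$, because $H\cap N\leq N_{q,R}$. Thus Lemma \ref{brown} applies.

If $\Delta_m(G)\cap\R_{\geq0}\chi=\varnothing$, then $G_\chi$ is of type $\FP_m$ by Proposition \ref{sufficient}. Otherwise $\Delta_m(G)$ contains $\chi$ or $0$. By Proposition \ref{necessary}, $G_\chi$ or $G$ is not of type $\FP_m$, and in either case $G_\chi$ is not.
\end{proof}

\section{Metabelian groups}\label{secmeta}

Let $A$, $G$, $Q$ be as in Theorem B, and let $\pi:G\to Q$ be the projection. Passing to a subgroup of finite index in $Q$ does not change $\Delta=\Delta(A)$ \cite{BS}. So we assume that $Q$ is free abelian of rank $r\geq1$, the case $r=0$ being trivial. Write $\Delta_m=\Delta_m(A)$. Fix a finitely generated subgroup $A_0$ that generates $A$ as a module. We recall two results:
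\begin{itemize}
\item a character $v\neq0$ lies outside $\Delta$ if and only if $\Ann A$ contains an element $1-f$ with $v>0$ on the support of $f$ \cite[Prop.~2.1]{BS};
\item $\Delta\cup\{0\}$ is a finite union of rational polyhedral cones \cite{BG2}.
\end{itemize}

Choose a smooth projective fan in $\Hom(Q,\R)$ such that $\Delta\cup\{0\}$ is a union of its cones. For instance, resolve by star subdivisions the fan of a suitable rational hyperplane arrangement; see \cite{CLS} for toric geometry. Let $v_1,\dots,v_\nu$ be the primitive generators of its rays, and write $v(q)=(v_i(q))_i$. Call $T\subseteq\{1,\dots,\nu\}$ a \emph{$\Delta$-set} if the $v_i$, $i\in T$, span a cone of the fan contained in $\Delta\cup\{0\}$. Choose $h\in\Z^\nu$ defining an ample divisor. After taking a multiple and translating its polytope, we may assume that all $h_i>0$.

For $I\subseteq\{1,\dots,\nu\}$, an \emph{$I$-cube} $M$ consists of abelian groups $M(J)$, $J\subseteq I$, and compatible maps $M(J')\to M(J)$ for $J\subseteq J'$. For $T\subseteq I$ let $K_T(M)$ be the total complex of the subcube of those $J$ that contain $I\smallsetminus T$, with $M(J)$ in degree $|J\cap T|$. Let $\Pi_T$ be the cube with $\Pi_T(J)=\Z$ if $J\cap T=\varnothing$ and $\Pi_T(J)=0$ otherwise. It is free on one generator at the vertex $I\smallsetminus T$. The complex $K_T(\Pi_{T'})$ is acyclic for $T\neq T'$, and $K_T(\Pi_T)$ is $\Z$ in degree $0$.

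\begin{lemma}\label{resolution}
Let $\mathcal D$ be a family of subsets of $I$, and let $0\leq n\leq\infty$. If $H_j(K_T(M))=0$ for all $T\notin\mathcal D$ and $j\leq n$, then $M$ has a resolution by direct sums of cubes $\Pi_T$ in which only $T\in\mathcal D$ occur in degrees $\leq n$.
\end{lemma}

\begin{proof}
The case $j=0$ shows that $M$ is generated at the vertices $I\smallsetminus T$ with $T\in\mathcal D$. So it is a quotient of a sum of such $\Pi_T$. The kernel $M'$ has $H_j(K_T(M'))=H_{j+1}(K_T(M))$ for $T\notin\mathcal D$, and we repeat the argument.
\end{proof}

Let $e_J\in\Z^\nu$ be the indicator vector of $J$.

\begin{lemma}\label{toric}
There are finitely generated subgroups $A(d)\leq A$, increasing in $d\in\Z^\nu$, and an integer $R_0>0$ such that
\begin{itemize}
\item[i)] $tA(d)=A(d-v(t))$ for $t\in Q$, and $tA_0\subseteq A(d)$ if $v(t)\geq-d$;
\item[ii)] if $d=\lfloor\rho h-v(q)\rfloor$ with $q\in E$ and real $\rho\geq R_0$, then for every $I$ the $I$-cube $B(J)=A(d-e_J)$ has $K_T(B)$ acyclic unless $T$ is a $\Delta$-set.
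\end{itemize}
\end{lemma}

\begin{proof}
Let $Y$ be the projective toric scheme over $\Z$ given by the fan. Its charts are $Y_\sigma=\operatorname{Spec}\Z Q_\sigma$, where $Q_\sigma$ is the monoid on which the cone $\sigma$ is non-negative. The modules $\Z Q_\sigma\cdot A_0\subseteq A$ glue to a coherent sheaf $\mathcal A$. Let $D_i$ be the divisor of $v_i$, and put $\mathcal A(d)=\mathcal A\otimes\mathcal O(\sum d_iD_i)$. The sections of $\mathcal A(d)$ over $Y_\sigma$ form the sum of the $tA_0$ with $v_i(t)\geq-d_i$ for all $v_i\in\sigma$. Let $A(d)=H^0(Y,\mathcal A(d))$, the intersection of these subgroups. It is finitely generated \cite[Thm.~III.5.2]{Ha}, and i) holds.

Let $y$ be a point of the support of $\mathcal A$ and $\sigma$ the smallest cone with $y\in Y_\sigma$. We claim that $\sigma\subseteq\Delta\cup\{0\}$; compare \cite[Lemma~2.2]{Te}. We may assume $\sigma\neq0$. The annihilator of $\mathcal A(Y_\sigma)$ is $\Z Q_\sigma\cap\Ann A$, so $y$ lies in the closure of a prime $\mathfrak p\supseteq\Ann A$ of $\Z Q$. The local ring of that closure at $y$ is a Noetherian domain and not a field, so it is dominated by a discrete valuation ring of its fraction field. The valuation $w$ is non-negative on $\Z$ and on $Q_\sigma$, and is positive on the non-invertible elements of $Q_\sigma$. So $w|_Q$ lies in the relative interior of $\sigma$. If $w>0$ on the support of $f\in\Z Q$, then $w(1-f)=0$, so $1-f\notin\mathfrak p$. Hence $w|_Q\in\Delta$, which proves the claim.

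Thus, if $T$ is not a $\Delta$-set, $\bigcap_{i\in T}D_i$ misses the support of $\mathcal A$. The Koszul complex of the $D_i$, $i\in T$, tensored with $\mathcal A(d-e_{I\smallsetminus T})$ is then exact. Its complex of global sections is $K_T(B)$. By i) we may assume that $q$ lies in a bounded fundamental domain for $Q$. Then the vectors $d-e_J-\lfloor\rho\rfloor h$ lie in a fixed finite set. By Serre's vanishing theorem \cite[Thm.~III.5.2]{Ha}, the terms of the complex have no higher cohomology once $\rho$ is large. So $K_T(B)$ is exact.
\end{proof}

\begin{lemma}\label{groupring}
Let $B$ be an $I$-cube of subgroups of $A$ such that $K_T(B)$ is acyclic unless $T$ is a $\Delta$-set, and let $M(J)=\Z[A/B(J)]$. Then $H_j(K_T(M))=0$ unless $T$ is a union of at most $j$ $\Delta$-sets.
\end{lemma}

\begin{proof}
The hypothesis is inherited by the subcube that defines $K_T$, so we may assume $T=I$. Splitting $M$ according to the cosets of $B(\varnothing)$, we may also assume $A=B(\varnothing)$. By Lemma \ref{resolution} and the Dold--Kan correspondence, there is a simplicial resolution $B_\bullet\to B$ with
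$$B_s(J)=\bigoplus_{F\cap J=\varnothing}B_{s,F},$$
where $F$ runs over the $\Delta$-sets in $I$. By the five lemma, $B_\bullet(\varnothing)/B_\bullet(J)\to A/B(J)$ is a weak equivalence. So $M_\bullet(J)=\Z[B_\bullet(\varnothing)/B_\bullet(J)]$ is a resolution of $M(J)$, and it suffices to prove the conclusion for each cube $M_s$. Now
$$M_s(J)=\bigotimes_{F\cap J\neq\varnothing}\big(\Z\oplus I(B_{s,F})\big),$$
with maps given by augmentations. Hence $M_s$ is a direct sum of cubes $\bigotimes_{F\in\mathcal T}\Pi_\varnothing/\Pi_F$, where $\mathcal T$ is a family of $\Delta$-sets and tensor products are taken vertexwise. Such a cube is resolved by the tensor product of the complexes $\Pi_F\to\Pi_\varnothing$ (Taylor's resolution). The term of degree $j$ is a sum of cubes $\Pi_{F_1\cup\dots\cup F_j}$, and $K_I$ of such a cube is acyclic unless $F_1\cup\dots\cup F_j=I$.
\end{proof}

Put $\ell_i(q,\rho)=\rho h_i-v_i(q)$, and cut $E\times[R_0,\infty)$ into polytopes by the hyperplanes $\ell_i\in\Z$ and $\rho\in\Z$. The group $A(q,\rho)=A(\lfloor\rho h-v(q)\rfloor)$ is constant on open cells, and it grows on passing to a face or increasing $\rho$. As all $h_i>0$, it contains $tA_0$ whenever $\rho$ exceeds a fixed multiple of $|t-q|$.

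For a split extension we could use the sets $A/A(q,\rho)$. In general we twist them as follows. Choose a section $s:Q\to G$ with $s(0)=1$. Choose $c$ so large that, for each cell $\tau$, the projections to $E$ of all cells containing $\tau$ lie in a ball of radius $c$ about a point of $Q$. For $g,g'\in G$ put $\omega(g,g')=g\,s(\pi(g^{-1}g'))\,g'^{-1}\in A$. If $\pi(g),\pi(g'),\pi(g'')$ are within distance $c$ of $q$, then $\omega(g,g')\omega(g',g'')\omega(g,g'')^{-1}$ is the translate by $\pi(g)$ of one of finitely many elements of $A$. After enlarging $R_0$, it lies in $A(q,\rho)$. So the condition $\omega(g,g')\in A(q,\rho)$ is an equivalence relation on $\{g\mid|\pi(g)-q|\leq c\}$. Let $X(q,\rho)$ be the set of classes.

Each class meets each fibre of $\pi$ in this range in one coset of $A(q,\rho)$. Thus, over the cells containing a given cell, a choice of $g$ identifies $X(q,\rho)$ with $A/A(q,\rho)$ by $a\mapsto[ag]$. Another choice changes all these identifications by the same translation. So $X$ is a system of sets, and it is $G$-equivariant for left multiplication. Its restrictions $X_R$ to $E\times\{R\}$, for integers $R\geq R_0$, satisfy the hypotheses of Lemma \ref{brown} with $N=A$.

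\begin{proposition}\label{morse}
Let $\Omega\subseteq E$ be a non-empty polyhedron defined by finitely many rational inequalities $w_l\geq c_l$. If $\operatorname{cone}\{w_l\}\cap\Delta_m=\varnothing$, then $H_j(\Omega;\tZ X_R)=0$ for all $j<m$ and $R\geq R_0$.
\end{proposition}

\begin{proof}
Call $T$ \emph{good} if some $e\in E$ has $v_i(e)<0$ for all $i\in T$ and $w_l(e)\geq0$ for all $l$. If $T$ is a union of at most $m$ $\Delta$-sets, then $\operatorname{conv}\{v_i\mid i\in T\}\subseteq\Delta_m$. So $T$ is good by \eqref{separation}.

Let $R'>R$ and $Z=\Omega\times[R,R']$. The vertices of $Z$ have rational coordinates with bounded denominators, so $\rho$ takes finitely many values on them. Filter $C_*(Z,\Omega\times\{R\};\Z X)$ by the maximum of $\rho$ on a cell. The factors are direct sums of complexes $D_\tau$, where $\tau$ is a cell on which $\rho$ is constant and greater than $R$, and $D_\tau$ is spanned by the cells $\sigma$ whose top face is $\tau$.

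Fix $\tau$. Let $d_i=\lfloor\ell_i\rfloor$ on its interior, and let $I$ be the set of $i$ with $\ell_i=d_i$ on $\tau$. Let $M$ be the $I$-cube $\Z[A/A(d-e_J)]$. For $\sigma\supseteq\tau$ we have $\Z X(\sigma)=M(J_\sigma)$, where $J_\sigma$ is the set of $i\in I$ with $\ell_i<d_i$ on the interior of $\sigma$. So $D_\tau=D_\tau(M)$ for an exact functor $D_\tau(-)$ from $I$-cubes to non-negatively graded complexes, which commutes with direct sums.

Up to a shift, $D_\tau(\Pi_T)$ is the augmented chain complex of the descending link of $\tau$ in the convex polyhedron $Z_T=Z\cap\{\ell_i\geq d_i,\ i\in T\}$. This descending link is a deformation retract of the set of unit vectors normal to $\tau$ that point into $Z_T$ and strictly decrease $\rho$. That set is a convex subset of an open hemisphere. If $T$ is good it is non-empty, since $(e,-\varepsilon)$ points into $Z_T$ for small $\varepsilon>0$. So $D_\tau(\Pi_T)$ is acyclic for good $T$.

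By Lemmas \ref{toric}, \ref{groupring} and \ref{resolution}, $M$ has a resolution involving only good $T$ in degrees $\leq m$. Hence $H_j(D_\tau)=0$ for $j\leq m$, and $H_j(\Omega;\Z X_R)\to H_j(Z;\Z X)$ is an isomorphism for $j<m$.

Now apply the same argument to $-\rho$. The vector $(0,1)$ increases every $\ell_i$, so this time the complexes are acyclic for all $T$. Hence $H_*(\Omega;\Z X_{R'})\to H_*(Z;\Z X)$ is an isomorphism. Its inverse is induced by the natural map from $X|_Z$ to the pullback of $X_{R'}$ along $Z\to\Omega$. So the transition map $H_j(\Omega;\Z X_R)\to H_j(\Omega;\Z X_{R'})$ is an isomorphism for $j<m$. The direct limit of these groups is $H_j(\Omega;\Z)$, and the result follows.
\end{proof}

\begin{proposition}\label{metasuff}
If $\Delta_m\cap\R_{\geq0}\chi=\varnothing$, then $G_\chi$ is of type $\FP_m$.
\end{proposition}

\begin{proof}
If $\chi=0$, apply Proposition \ref{morse} with $\Omega=E$, and then Lemma \ref{brown}. Let $\chi\neq0$. As $\Delta_m\cup\{0\}$ is a finite union of polyhedral cones, there are linearly independent rational forms $w_1,\dots,w_r$ whose cone contains $\chi$ and misses $\Delta_m$. Put $\Omega=\{w_1,\dots,w_r\geq0\}$. A finite intersection of rational translates of $\Omega$ is again such a translate. By Proposition \ref{morse} and Mayer--Vietoris, $H_j(-;\tZ X_R)$ vanishes for $j<m$ on every finite union of these translates, and hence on every union. The union of the $t+\Omega$ with $t\in Q\cap\Omega_R$ lies in $\Omega_R$ and contains $\{\chi\geq-R+c'\}$ for a constant $c'$. So Lemma \ref{brown} applies.
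\end{proof}

For the converse we use twisted coefficients, provided by the next lemma.

\begin{lemma}\label{character}
Let $u\in\Delta$ be rational. There are a subgroup $Q'$ of finite index in $Q\cap\ker u$ and a homomorphism $\psi:A\to\C^\times$ such that $\psi(tA_0)=1$ if $u(t)>0$, and $\psi(tA_0)\neq1$ if $t\in Q'$.
\end{lemma}

\begin{proof}
Let $B=\Z Q_u\cdot A_0$ and let $u(t_1)>0$ generate $u(Q)$. If $t_1B=B$ then $B=A$, contrary to $u\in\Delta$. So $B/t_1B$ is a non-zero $\Z[Q\cap\ker u]$-module generated by $A_0$. Take a simple quotient. It is finite, so a subgroup $Q'$ of finite index acts trivially on it. Choose a homomorphism from it to $\C^\times$ that is non-trivial on $A_0$, and extend from $B$ to $A$ using that $\C^\times$ is divisible.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Proposition \ref{metasuff}, it remains to show that $G_\chi$ is not of type $\FP_m$ if $\Delta_m$ meets $\R_{\geq0}\chi$. If $0\in\Delta_m$, we may assume $\chi=0$. Otherwise $\chi\in\Delta_m$. Since $\Sigma^m(G,\Z)$ is open and rational points are dense in $\Delta_m$, we may then assume that $\chi$ is rational.

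Let $k\leq m$ be minimal with $\chi\in\Delta_k$. Then $\Delta_{k-1}\cap\R_{\geq0}\chi=\varnothing$, where $\Delta_0=\varnothing$. Write $\chi=u_1+\dots+u_k$ with $u_j\in\Delta$ rational. By minimality, the $u_j$ are linearly independent if $\chi\neq0$, and any $k-1$ of them are if $\chi=0$. Let $L$ be a large number in $\bigcap_ju_j(Q)$.

\smallskip
1. We choose the coefficients. By translating the homomorphisms of Lemma \ref{character}, we get $\psi_j:A\to\C^\times$ with $\psi_j(tA_0)=1$ if $u_j(t)>-L$, and $\psi_j(tA_0)\neq1$ for $t$ in a coset $t_j+Q'_j$ of the hyperplane $u_j=-L$. The groups $Q'_j$ do not depend on $L$. Put $\psi=\prod\psi_j$.

For each $R$, the group $A(q,R)$ lies in the sum of the $tA_0$ with $|t-q|$ bounded independently of $q$. So there is an increasing sequence of positive integers $c_R$, independent of $L$, such that
$$\psi(A(q,R))=1\quad\text{for }q\in P_R=\{u_j>-L+c_R,\ 1\leq j\leq k\}.$$
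Put $P=P_{R_0}$. We claim that there is $R_1\geq R_0$ such that for all large $L$
\begin{equation}\label{barrier}
\psi(A(q,R_1))\neq1\quad\text{for all }q\in\partial P.
\end{equation}
Indeed, let $q\in\partial P$ have $u_j(q)=-L+c_{R_0}$. If $\chi\neq0$, linear independence gives a point $t\in t_j+Q'_j$, at distance from $q$ bounded independently of $q$ and $L$, with $u_i(t)>-L$ for all $i\neq j$. If $\chi=0$, then $u_l(q)>0$ for some $l\neq j$. We find $t$ in the same way using the forms other than $u_l$, and $u_l(t)>-L$ holds because $L$ is large. In both cases $\psi=\psi_j$ is non-trivial on $tA_0$, which proves \eqref{barrier}.

\smallskip
2. We construct a relative cycle. For $I\subseteq\{1,\dots,k\}$ put
$$\Omega_R^I=\Omega_R\cap\{u_j\leq-L+c_R,\ j\in I\}.$$
If $L$ is large compared with $R$, this set is empty precisely when $|I|=k$. By the nerve theorem, $H_{k-1}(\Omega_R;\Z_{P_R})=\Z$, and the map to this group from $H_{k-1}(\Omega_{R_0};\Z_P)$ is an isomorphism.

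Let $|I|\leq k-2$. The cone spanned by $\chi$ and the $-u_j$, $j\in I$, misses $\Delta_{k-1-|I|}$, since otherwise $\Delta_{k-1}$ would meet $\R_{\geq0}\chi$. By Proposition \ref{morse}, $H_{k-2-|I|}(\Omega^I_{R_0};\tZ X_{R_0})=0$. The Mayer--Vietoris spectral sequence of the pair $(\Omega_{R_0},\bigcup_j\Omega_{R_0}^{\{j\}})$ now gives $H_{k-2}(\Omega_{R_0};(\tZ X_{R_0})_P)=0$. So there is a cycle
$$z=\sum n_xx\in C_{k-1}\big(\Omega_{R_0};(\Z X_{R_0})_P\big)$$
whose augmentation generates $H_{k-1}(\Omega_{R_0};\Z_P)$.

\smallskip
3. We twist this cycle. Let $\C_\psi$ be $\C$ with $A$ acting through $\psi$, and put
\begin{align*}
\cH(R)&=H_{k-1}\big(A;\C_\psi\otimes C_*(\Omega_R;\Z X_R)\big),\\
\cH'(R)&=H_{k-1}\big(A;\C_\psi\otimes C_*(\Omega_R;(\Z X_R)_P)\big).
\end{align*}
We have $H_*(B;\C_\psi)=0$ for every $B\leq A$ with $\psi(B)\neq1$. By \eqref{barrier} and Shapiro's lemma, the cells in $\partial P$ contribute nothing to $\cH(R_1)$. As $P$ is open and closed in $E\smallsetminus\partial P$, the map $\cH(R_1)\to\cH'(R_1)$ is surjective.

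Over the convex set $P$, the system $X_{R_0}/\ker\psi$ is a locally constant system of $\psi(A)$-torsors, so it is constant. Hence there are maps $\varphi:X_{R_0}(q)\to\C^\times$ for $q\in P$, compatible with the structure maps, such that $\varphi(ax)=\psi(a)\varphi(x)$. Then $\sum n_x\varphi(x)\otimes x$ is a cycle, and it defines a class $\zeta\in\cH'(R_0)$. Over $P_R$ the map $\varphi$ factors through $X_R$. So $1\otimes x\mapsto\varphi(x)^{-1}$ defines an $A$-invariant chain map
$$\C_\psi\otimes C_*\big(\Omega_R;(\Z X_R)_P\big)\to C_*(\Omega_R;\C_{P_R}).$$
It sends the image of $\zeta$ to the class of the augmentation of $z$. By step 2 this class is non-zero if $L$ is large compared with $R$. Therefore, for every $R\geq R_1$ there is a $\psi\neq1$ for which $\cH(R_1)\to\cH(R)$ is non-zero.

\smallskip
4. Suppose that $G_\chi$ is of type $\FP_k$. By Lemma \ref{brown} there are $R_1<R_2<\dots<R_{k+1}$ such that each step induces zero on $H_j(\Omega_R;\tZ X_R)$ for all $j<k$. These numbers do not depend on $\psi$. As $H_*(A;\C_\psi)=0$, we may replace $\Z X_R$ by $\tZ X_R$ in the definition of $\cH(R)$. Thus $\cH(R)$ has a natural filtration of length $k$ whose factors are subquotients of the groups $H_{k-1-j}(A;\C_\psi\otimes H_j(\Omega_R;\tZ X_R))$. So $\cH(R_1)\to\cH(R_{k+1})$ is zero for every $\psi\neq1$, contradicting step 3.
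\end{proof}

\section{Bredon Sigma invariants}\label{secbredon}

Let $\Gamma$ be finitely generated and $\chi\neq0$. By \cite[Thm.~B and Section~6]{KM}, $[\chi]\in\US^m(\Gamma,\underline\Z)$ if and only if $\Gamma$ has finitely many conjugacy classes of finite subgroups and the following two conditions hold:
\begin{itemize}
\item[a)] some subgroup $\widetilde\Gamma$ of finite index contains $\Gamma'$ and all finite subgroups $K$, and satisfies $N_{\widetilde\Gamma}(K)(\ker\chi\cap\widetilde\Gamma)=\widetilde\Gamma$ for all of them;
\item[b)] for every finite $K$, the restriction of $\chi$ to $C_\Gamma(K)$ is non-zero and represents a point of $\Sigma^m(C_\Gamma(K),\Z)$.
\end{itemize}
Also, $\Gamma$ is of type $\UFP_m$ if and only if it has finitely many conjugacy classes of finite subgroups and their centralisers are of type $\FP_m$; see \cite[Thm.~1.1]{KMN}.

\begin{lemma}\label{criterion}
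$[\chi]\in\US^m(\Gamma,\underline\Z)$ if and only if $\ker\chi$ has finitely many conjugacy classes of finite subgroups and $C_\Gamma(K)_\chi$ is of type $\FP_m$ for every finite $K$. The first of these conditions implies $\chi(C_\Gamma(K))\neq0$.
\end{lemma}

\begin{proof}
The $\Gamma$-conjugacy class of $K$ splits into $|\chi(\Gamma):\chi(N_\Gamma(K))|$ classes under $\ker\chi$. Condition a) makes this index finite. Conversely, if $\ker\chi$ has finitely many classes, then $\widetilde\Gamma=\chi^{-1}(\bigcap_K\chi(N_\Gamma(K)))$ satisfies a). Moreover $\chi(C_\Gamma(K))\neq0$, because $C_\Gamma(K)$ has finite index in $N_\Gamma(K)$.
\end{proof}

The next lemma is well known; compare \cite[Thm.~2.4]{MN}.

\begin{lemma}\label{classes}
In the virtually torsion-free case of Theorem C.1, every subgroup $\Gamma_1\leq\Gamma$ has finitely many conjugacy classes of finite subgroups.
\end{lemma}

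\begin{proof}
The group $\Gamma_1$ has a finite normal series whose factors are finite or torsion-free abelian of finite rank. Let $B$ be the bottom factor. By induction it suffices to show that the finite subgroups with a given image $K$ in $\Gamma_1/B$ fall into finitely many classes. This is clear if $B$ is finite. Otherwise their $B$-conjugacy classes, if there are any, correspond to $H^1(K,B)$. This group has finite rank and finite exponent, so it is finite.
\end{proof}

\begin{proof}[Proof of Theorem C]
In both parts $C_G(K)$ has finite index in $C_\Gamma(K)$. Part 2 follows from Lemma \ref{criterion} and Theorem B. In part 1, if $\Gamma$ is not virtually torsion-free, it has finite subgroups of unbounded order and the invariant is empty. Otherwise apply Lemmas \ref{criterion} and \ref{classes}, and Theorem A for the group $C_G(K)$ with normal subgroup $C_N(K)$. By \eqref{sandwich} we have $n_0M^K\subseteq C_N(K)\subseteq M^K$. Since $M^K\otimes\Z_p=(M\otimes\Z_p)^K$, the Lie algebras attached to $C_G(K)$ are the $\uu_p^K$.
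\end{proof}

\begin{proof}[Proof of Theorem D]
1. Let $\chi$ be a character of $\Gamma$, possibly zero. Let $K$ be finite, put $C=C_G(K)$, and suppose that $a\chi|_C\in\Delta_m(C)$ with $a\geq0$. By Theorems A and C it suffices to show that $a\chi|_G\in\Delta_{scm}(G)$.

A weight of $H_i(\uu_p^K)$ is the restriction of a sum of $i$ weights of $\uu_p$. Each of these is a non-empty sum of at most $c$ elements of $\cW_1$. So $a\chi$ agrees on $C$ with a non-empty positive combination of at most $cm$ elements of $\cW_1$. The set $\cW_1$ is $K$-invariant. Averaging over $K$, we get a $K$-invariant $\delta\in\Delta_{scm}(G)$ with $\delta|_C=a\chi|_C$. Now $\delta-a\chi|_G$ extends to a character of $GK=G\rtimes K$ that vanishes on the centraliser of $K$. By Lemmas \ref{criterion} and \ref{classes} it is zero.

2. Every element of every $\Delta_n(G)$ is a non-empty positive combination of elements of $\cW_1$. By Carath\'eodory's theorem, it lies in $\Delta_d(G)$ if it is non-zero, and in $\Delta_{d+1}(G)$ if it is zero. The second case does not occur if $\Gamma$ is of type $\FP_\infty$. So in the stated ranges $\Sigma^m(\Gamma,\Z)=\Sigma^{scm}(\Gamma,\Z)$, and part 1 applies. The last assertion is Example \ref{sharp}.
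\end{proof}

\section{Examples}

\begin{example}\label{sharp}
Let $B=\langle a,t\mid tat^{-1}=a^2\rangle$, let $G=B^d$ with $d\geq2$, and let $\Gamma=G\rtimes K$, where the cyclic group $K$ of order $d$ permutes the factors. Then $\uu_2=\Q_2^d$ is abelian with linearly independent weights $\alpha_1,\dots,\alpha_d$, and $\Gamma$ is of type $\FP_\infty$. The character $\chi=\sum\alpha_i$ extends to $\Gamma$, and $\R_{\geq0}\chi$ misses $\Delta_{d-1}(G)$. Its restriction to $C_G(K)\cong B$ is $d$ times the weight of $\uu_2^K$. So $[\chi]$ lies in $\Sigma^{d-1}(\Gamma,\Z)$ but not in $\US^1(\Gamma,\underline\Z)$.
\end{example}

\begin{example}
Let $p$ be an odd prime and let $N$ be the free nilpotent Lie $\Z[1/p]$-algebra of class two on $x_1,x_2,x_3$, regarded as a group. Let $G=N\rtimes\Z^3$, where the $i$th generator multiplies $x_i$ by $p$ and fixes the other $x_j$. Then $\cW_1=\{\alpha_1,\alpha_2,\alpha_3\}$ gives the vertices of a spherical triangle. The space $H_2(\uu_p)$ is the degree three part of the free Lie algebra. So $\cW_2$ consists of $\alpha_1+\alpha_2+\alpha_3$ and the $2\alpha_i+\alpha_j$ with $i\neq j$.

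Let $\Gamma=G\rtimes C_2$, where $C_2$ centralises $\Z^3$ and sends each $x_i$ to $-x_i$. For every subgroup $K$ of order two, $\uu_p^K=[\uu_p,\uu_p]$ is abelian with weights $\alpha_i+\alpha_j$, $i\neq j$. Theorems A and C give the following.

The set $\Sigma^1(\Gamma,\Z)^c$ consists of the three vertices, and $\US^1(\Gamma,\underline\Z)^c$ is obtained by adding the midpoints of the sides. The set $\Sigma^2(\Gamma,\Z)^c$ is the boundary of the triangle together with its barycentre, and $\US^2(\Gamma,\underline\Z)^c$ is obtained by adding the three arcs that join the midpoints. For $m\geq3$ both complements are the whole triangle.
\end{example}

\end{document}
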